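\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\one}{{\bf 1}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{openproblem}[theorem]{Open Problem}

\title{Solving Two-Sparse Linear Programs in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

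\begin{document}
\maketitle

\begin{abstract}
We show that a linear program with $n$ bounded variables, each occurring in at most two equality constraints, can be solved to additive accuracy $\epsilon$ in expected time $O(n\poly\log(nW/\epsilon))$, where $W$ bounds the input numbers. The class contains minimum-cost generalized flow with arbitrary gains, and the bound extends to separable convex costs. For this class it settles the input-sparsity problem of Song~\cite{son26}, and it needs no matrix-multiplication term. Three occurrences per variable already suffice to express every linear program.
\end{abstract}

\section{Introduction}

Every algorithm for linear programming has to read the constraint matrix. For $A\in\R^{d\times n}$, this takes $\nnz(A)$ operations. We want to know when solving the program costs only polylogarithmic factors more.

Polynomial time was first reached by the ellipsoid method~\cite{kha79} and then by interior-point methods~\cite{kar84,ren88}. Renegar's method halves the duality gap in $O(\sqrt n)$ Newton steps. Later work made these steps cheaper~\cite{vai89,cls19}, fewer~\cite{ls14}, or both~\cite{bll21}. Song~\cite{son26} recently took another route. For $n=O(d)$, he computes one projection matrix per constant-factor reduction of the gap and completes the reduction with coordinate updates. The cost is $n^\omega$ up to logarithmic factors, where $\omega$ is the exponent of matrix multiplication. For general $d$, he obtains $\sqrt{\nnz(A)nd}+d^{5/2}$ and asks whether $\nnz(A)+d^\omega$ is possible.

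\paragraph{Two nonzeros per column.}
We call $A$ \emph{two-sparse} if each column has at most two nonzero entries. The main example is generalized flow: one unit entering an edge leaves it as $\gamma_e>0$ units, where the gain $\gamma_e$ models a loss, an exchange rate, or a discount. Generalized assignment relaxations are also two-sparse. The duals are programs with two variables per inequality, which include deterministic Markov decision processes.

Goldberg, Plotkin, and Tardos~\cite{gpt91} gave combinatorial polynomial algorithms for generalized maximum flow, and Wayne~\cite{way02} gave one for the minimum-cost problem. Dadush, Koh, Natura, Olver, and V\'egh~\cite{dkn24} proved that two-sparse programs are solvable in strongly polynomial time. The fastest high-accuracy algorithms are interior-point methods. Daitch and Spielman~\cite{ds08} reached $n^{3/2}$ for lossy networks, Lee and Sidford~\cite{ls14} reached $n\sqrt d$, and Jiang, Kapralov, Li, and Sidford~\cite{jkls25} reached $n+d^{3/2}$. Two-sparse convex objectives are also studied by path following in~\cite{tsf26}. When all gains equal one, Chen, Kyng, Liu, Peng, Probst Gutenberg, and Sachdeva~\cite{ckl22} achieved $n^{1+o(1)}$. Their algorithm routes flow around cycles, and a cycle with gains does not conserve flow.

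\subsection{Key research questions}

On sparse networks, where $n=O(d)$, all three interior-point bounds equal $n^{3/2}$. The extra factor $\sqrt n$ is the number of Newton steps. This leaves two questions.
\begin{enumerate}
\item Can every two-sparse linear program be solved to high accuracy in nearly linear time?
\item Does the same hold for convex costs?
\end{enumerate}
We answer both affirmatively.

\subsection{Our results}

\paragraph{Linear costs.}
The first theorem places no condition on the signs of the entries, the gains, or the rank.

\begin{theorem}[Informal version of Theorem~\ref{thm:lp}]\label{thm:lp_informal}
Let $A\in\R^{d\times n}$ be two-sparse with no zero row, and suppose that
\[
 \OPT:=\min\{c^\top x:Ax=b,\ \ell\le x\le u\}
\]
is feasible. Let $W\ge2$ bound the absolute values of all entries of $A,b,c,\ell,u$. For $0<\epsilon\le1$, a randomized algorithm finds $x_{\rm out}$ with
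\[
 \ell\le x_{\rm out}\le u,\qquad \|Ax_{\rm out}-b\|_1\le\epsilon,\qquad c^\top x_{\rm out}\le\OPT+\epsilon
\]
in expected time $O(n\poly\log(nW/\epsilon))$.
\end{theorem}

Table~\ref{tab:times} compares this bound with earlier ones. Ordinary minimum-cost flow is the case of unit gains. We need that case as a subroutine and prove it on the way to arbitrary gains.

\paragraph{Convex costs.}
The second theorem covers both the flow form and the potential form of the problem. It uses only function values.

\begin{theorem}[Informal version of Theorem~\ref{thm:convex}]\label{thm:convex_informal}
Let $A$ be as above, with columns $a_1,\ldots,a_n$, and let $f_1,\ldots,f_n:\R\to\R$ be convex and $W$-Lipschitz. Each of the problems
\[
 \min_{x\in[0,1]^n}\ \sum_{e=1}^nf_e(x_e)+\|Ax-b\|_1,
 \qquad
 \min_{y\in[-1,1]^d}\ \sum_{e=1}^nf_e(a_e^\top y)
\]
can be solved to additive error $\epsilon$ in expected time $O(n\poly\log(nW/\epsilon))$.
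\end{theorem}

\begin{table}[!ht]
\centering
\begin{tabular}{|l|l|l|l|l|}
\hline
Year & Authors & Reference & Class & Running time\\
\hline
2008 & Daitch, Spielman & \cite{ds08} & lossy flow & $n^{3/2}$\\
2014 & Lee, Sidford & \cite{ls14} & lossy flow & $n\sqrt d$\\
2025 & Jiang, Kapralov, Li, Sidford & \cite{jkls25} & generalized flow & $n+d^{3/2}$\\
2026 & Song & \cite{son26} & $\nnz(A)=O(n)$ & $n\sqrt d+d^{5/2}$\\
2026 & This work & Theorem~\ref{thm:lp_informal} & two-sparse & $n$\\
\hline
\end{tabular}
\caption{High-accuracy bounds for $n$ variables (edges) and $d$ equalities (vertices). Factors polynomial in $\log(nW/\epsilon)$ are omitted.}
\label{tab:times}
\end{table}

\paragraph{The method and its sources.}
We take two ideas from Song~\cite{son26}: keep one preconditioner fixed while the gap shrinks by a constant factor, and update large coordinates more often than small ones. His preconditioner is a dense projection. Ours is a sparse congestion approximator, the object that Sherman~\cite{she13} and Kelner, Lee, Orecchia, and Sidford~\cite{klos14} used for undirected flows.

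Section~\ref{sec:step} shows that one long step in the wide neighborhood of Kojima, Mizuno, and Yoshise~\cite{kmy89} needs only a low-accuracy solution of a sparse monotone problem. Section~\ref{sec:local} solves that problem with nearly linearly many local updates. It combines exponential weights with a lookahead in the spirit of the extragradient method~\cite{kor76,nem04}, and it simulates the dynamics by threshold events, as in quantized-state integration~\cite{kj01}.

Gains enter in Section~\ref{sec:labels}. Daitch and Spielman~\cite{ds08} rescale vertices so that the $\ell_2$ energy of a lossy network becomes a graph energy. We need the analogous statement for $\ell_1$. We prove that any near-minimizer of $\|A^\top g\|_1$ over $g\ge\one$ is such a rescaling, up to a logarithmic factor. We then compute a near-minimizer from polylogarithmically many ordinary flow problems. Both arguments use lattice comparisons of the kind developed by Topkis~\cite{top78}.

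\subsection{Open problems}

We do not resolve Song's problem for general matrices. A variable occurring in $k$ rows can be replaced by $k$ copies, joined in a path by equalities. Each copy then occurs in at most three rows. Hence Theorem~\ref{thm:lp_informal} with ``three'' in place of ``two'' would solve all bounded-box programs in nearly linear time. The following weaker statement is also open.

\begin{openproblem}[Three nonzeros per column]
Can bounded-box programs with three nonzeros per column be solved in $O((n+d^\omega)\poly\log(nW/\epsilon))$ time?
\end{openproblem}

Our bounds count arithmetic operations, and we have not optimized the power of the logarithm. Randomness is used only in Lemma~\ref{lem:graph}.

\begin{openproblem}[Determinism and bit complexity]
Does Theorem~\ref{thm:lp_informal} hold for a deterministic algorithm, with time measured in bit operations?
\end{openproblem}

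\section{Preliminaries}

Section~\ref{sec:notation} sets up notation and the model of computation. Sections~\ref{sec:graph} and~\ref{sec:mw} state the two results that we use without proof.

\subsection{Notation}\label{sec:notation}
Let $[n]:=\{1,\ldots,n\}$, $t_+:=\max\{t,0\}$, and $t_-:=\max\{-t,0\}$. Products, quotients, and inequalities of vectors are taken coordinatewise, as are the maximum $w\vee w'$ and the minimum $w\wedge w'$. The all-ones vector is $\one$, the indicator vector of a set $S$ is $\chi_S$, and $\chi_v:=\chi_{\{v\}}$. Column $e$ of $A$ is $a_e$. Logarithms without a base are natural.

\paragraph{Arithmetic model.}
An exact real arithmetic operation, comparison, square root, logarithm, or fair coin flip costs one unit of time. So does one evaluation of a cost function $f_e$.

\subsection{Congestion approximators for graphs}\label{sec:graph}
In an undirected graph with capacities, $\cut(S)$ is the total capacity of the edges leaving $S$. A demand is a vector $f$ on the vertices with sum zero, and $f(S):=\sum_{v\in S}f_v$. A flow has congestion $K$ if each edge carries at most $K$ times its capacity.

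\begin{lemma}[\cite{rst14,pen16,lrw25}]\label{lem:graph}
Consider a connected undirected graph with $m$ edges and integer capacities in $[1,U]$, and let $0<\zeta<1/2$. For some $K_0=\poly\log(mU/\zeta)$, a randomized algorithm outputs in $m\poly\log(mU/\zeta)$ time a family $\cC$ of vertex sets with the following properties.
\begin{itemize}
\item[(a)] Each vertex lies in at most $K_0$ sets of $\cC$.
\item[(b)] With probability at least $1-\zeta$, every demand $f$ with $|f(S)|\le\cut(S)$ for all $S\in\cC$ can be routed with congestion $K_0$.
\end{itemize}
\end{lemma}

The cited constructions succeed with high probability. Taking the union of $O(\log(1/\zeta))$ independent outputs gives the stated dependence on $\zeta$.

\subsection{Multiplicative weights}\label{sec:mw}

\begin{lemma}[\cite{ahk12}]\label{lem:mw}
Let $m\ge2$ and $T\ge4\log m$, and let $v_1,\ldots,v_T\in[-\beta,\beta]^m$ be revealed one at a time. In $O(m)$ time per round, a deterministic algorithm chooses a distribution $q_t$ on $[m]$ before seeing $v_t$, such that
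\[
 \max_{k\in[m]}\frac1T\sum_{t=1}^Tv_{t,k}\le\frac1T\sum_{t=1}^T\langle q_t,v_t\rangle+2\beta\sqrt{\frac{\log m}T}.
\]
\end{lemma}

\section{Two-sparse LP algorithm and its analysis}\label{sec:main}

Section~\ref{sec:defs} defines the objects passed between the subroutines. In Section~\ref{sec:init}, we reach a standard form with an explicit starting point. In Section~\ref{sec:alg}, we assemble the algorithm from the subroutines of Sections~\ref{sec:step}--\ref{sec:labels}. Sections~\ref{sec:lp} and~\ref{sec:convex} derive the two theorems of the introduction.

\subsection{Definitions}\label{sec:defs}

We solve a primal and a dual problem together. For an instance $(A,b,c)$, $x\in[0,1]^n$, and $y\in[-1,1]^d$, define
\begin{equation}\label{eq:pd}
 \cP(x):=c^\top x+\|Ax-b\|_1,\qquad
 \cD(y):=b^\top y-\sum_{e=1}^n(a_e^\top y-c_e)_+.
\end{equation}
We have $\cP(x)\ge c^\top x+y^\top(b-Ax)\ge\cD(y)$. Thus the \emph{gap} $\cP(x)-\cD(y)$ bounds the error of both $x$ and $y$.

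\begin{definition}[Oriented, balanced, and regular matrices]\label{def:matrices}
A matrix is \emph{oriented} if each column has at most one positive and at most one negative entry. We then write
\[
 a_e=\alpha_e\chi_{i(e)}-\beta_e\chi_{j(e)},\qquad \alpha_e,\beta_e\ge0.
\]
If $a_e$ has fewer than two nonzeros, then $i(e)=j(e)$ and the missing coefficients are zero. A column with exactly one nonzero is a \emph{loop}. For an oriented $A\in\R^{d\times n}$, we use two further terms.
\begin{itemize}
\item[(a)] A vector $g>0$ \emph{balances} $A$ if $\alpha_eg_{i(e)}=\beta_eg_{j(e)}$ whenever $\alpha_e,\beta_e>0$.
\item[(b)] For $\Gamma\ge\max\{2,n\}$, the matrix is \emph{$\Gamma$-regular} if its entries have magnitude at most $\Gamma$ and every row contains a loop of magnitude at least $1/\Gamma$.
\end{itemize}
\end{definition}

When the column is clear, we write $i,j$ for $i(e),j(e)$. A balancing vector turns $A$ into a weighted incidence matrix. The next definition asks only that this hold approximately in $\ell_1$.

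\begin{definition}[Labeling]\label{def:labeling}
Let $A$ be oriented and $g>0$. Put $P_e:=\alpha_eg_i$ and $Q_e:=\beta_eg_j$. For $w,\varphi\in\R^d$, define $\cE(w):=\|A^\top w\|_1$ and
\[
 \Phi_g(\varphi):=\sum_{e=1}^n\Big(\min\{P_e,Q_e\}|\varphi_i-\varphi_j|+(P_e-Q_e)_+|\varphi_i|+(Q_e-P_e)_+|\varphi_j|\Big).
\]
We call $g$ a \emph{$\kappa$-labeling} of $A$ if $\Phi_g(\varphi)\le\kappa\,\cE(g\varphi)$ for all $\varphi$.
\end{definition}

The triangle inequality always gives $\cE(g\varphi)\le\Phi_g(\varphi)$. If $g$ balances $A$, then equality holds column by column, so $g$ is a $1$-labeling.

\begin{definition}[Approximator]\label{def:approx}
Let $K\ge2$. A matrix $R$ is a \emph{$K$-approximator} for $A$ if the following hold for $B:=RA$.
\begin{itemize}
\item[(a)] Each column of $R$ and of $B$ has at most $K$ nonzeros.
\item[(b)] Each row of $B$ is nonzero and has $\ell_1$ norm at most one.
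\item[(c)] For every $r\in\R^d$, some $h$ satisfies $Ah=r$ and $\|h\|_\infty\le K\|Rr\|_\infty$.
\end{itemize}
\end{definition}

\begin{definition}[Centered triple]\label{def:centered}
For a standard-form program $\min\{c^\top x:Ax=b,\ x\ge0\}$ with $n$ variables, a triple $(x,y,s)$ is \emph{$\mu$-centered} if
\[
 Ax=b,\qquad A^\top y+s=c,\qquad x,s>0,\qquad xs\ge\mu\one,\qquad \langle x,s\rangle\le2n\mu.
\]
\end{definition}

\subsection{Orientation and initialization}\label{sec:init}

Columns with two entries of the same sign are removed by a known doubling construction~\cite{hoc04}. We check that it preserves the gap.

\begin{lemma}[Orientation]\label{lem:orient}
From a two-sparse instance, one can build in linear time an oriented instance with $2d$ rows and $2n$ columns, whose entries agree with the original ones up to sign. A pair with gap $\eta$ for the new instance gives a pair with gap at most $\eta/2$ for the original one.
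\end{lemma}
\begin{proof}
For each nonzero $A_{ve}$, choose $\sigma_{ve}\in\{\pm1\}$ so that the two numbers $\sigma_{ve}A_{ve}$ in a two-entry column have opposite signs. The new rows are $(v,\pm1)$ and the new columns are $(e,\pm1)$. For $\tau\in\{\pm1\}$, put the entry $\tau\sigma_{ve}A_{ve}$ in row $(v,\tau\sigma_{ve})$ and column $(e,\tau)$. Set $\widetilde b_{(v,\tau)}:=\tau b_v$ and $\widetilde c_{(e,\tau)}:=c_e$. The resulting matrix $\widetilde A$ is oriented.

Given $(\widetilde x,\widetilde y)$, let $x_e:=(\widetilde x_{(e,1)}+\widetilde x_{(e,-1)})/2$ and $y_v:=(\widetilde y_{(v,1)}-\widetilde y_{(v,-1)})/2$. Substitution gives
\[
 (Ax-b)_v=\frac12\sum_\tau\tau(\widetilde A\widetilde x-\widetilde b)_{(v,\tau)},\qquad
 a_e^\top y-c_e=\frac12\sum_\tau(\widetilde a_{(e,\tau)}^\top\widetilde y-c_e).
\]
By convexity of $|t|$ and $t_+$, we have $\cP(x)\le\widetilde\cP(\widetilde x)/2$ and $\cD(y)\ge\widetilde\cD(\widetilde y)/2$.
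\end{proof}

Next we subdivide each column. For an oriented instance with entries bounded by $W\ge2$, set $H_0:=5(n+1)W$. The nonnegative variables are $x_e,x'_e,t_e^\pm$ for each column and $t_v^\pm$ for each row. The constraints are
\begin{equation}\label{eq:standard}
\begin{aligned}
 \sum_{e:i(e)=v}\alpha_ex_e+\sum_{e:j(e)=v}\beta_ex'_e+t_v^+-t_v^-&=b_v+\sum_{e:j(e)=v}\beta_e &&\text{for each row }v,\\
 -x_e-x'_e+t_e^+-t_e^-&=-1 &&\text{for each column }e.
\end{aligned}
\end{equation}
The costs of $x_e,x'_e,t_e^\pm,t_v^\pm$ are $c_e,0,4H_0,1$, respectively. Write $\bar A$ for the constraint matrix and $\bar n$ for its number of columns.

\begin{lemma}[Initialization]\label{lem:init}
The program in Eq.~\eqref{eq:standard} has the following properties.
\begin{itemize}
\item[(a)] The matrix $\bar A$ is oriented, and each row has a loop with entry one. If $g$ balances $A$, then $g$ extends to a vector that balances $\bar A$: give row $e$ the value $\max\{\alpha_eg_i,\beta_eg_j\}$, or $1$ if $a_e=0$.
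\item[(b)] There is an explicit $\mu_0$-centered triple with $\mu_0=2H_0/5$, whose primal variables and slacks lie in $[1/10,5H_0]$.
\item[(c)] A $\mu$-centered triple gives, in linear time, a pair with gap at most $2\bar n\mu$ in Eq.~\eqref{eq:pd}.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
The column of $x_e$ has entries $\alpha_e$ and $-1$, and that of $x'_e$ has entries $\beta_e$ and $-1$. All other columns are loops. If $g$ balances $A$, then each nonzero number among $\alpha_eg_i$ and $\beta_eg_j$ equals their maximum.

{\bf Proof of Part (b).}
Give the rows $v$ dual value zero and the rows $e$ dual value $H_0$. The slacks of $x_e,x'_e,t_e^+,t_e^-,t_v^\pm$ are $c_e+H_0,H_0,3H_0,5H_0,1$. Set $x_e=x'_e=1/2$ and $t_e^\pm=2/15$. The remaining residual $r_v$ in row $v$ has $|r_v|\le(n+1)W\le\mu_0$. Set $t_v^\pm:=\mu_0+(r_v)_\pm$. All constraints now hold, and every product of a variable and its slack lies in $[\mu_0,2\mu_0]$.

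{\bf Proof of Part (c).}
Let $\widehat x_e:=\min\{x_e,1\}$. Both $|\widehat x_e-x_e|$ and $|1-\widehat x_e-x'_e|$ are at most $|x_e+x'_e-1|\le t_e^++t_e^-$. Since $|c_e|+\alpha_e+\beta_e\le4H_0$, the value $\cP(\widehat x)$ is at most the primal objective.

Let $y$ be the dual values of the rows $v$, and let $y_e$ be the dual value of row $e$. The slacks of $t_v^\pm$ give $y\in[-1,1]^d$. Those of $x_e$ and $x'_e$ give
\[
 y_e\ge\max\{\alpha_ey_i-c_e,\ \beta_ey_j\}=\beta_ey_j+(a_e^\top y-c_e)_+.
\]
Therefore the dual objective $b^\top y+\sum_e(\beta_ey_j-y_e)$ is at most $\cD(y)$. The two objectives differ by the sum of the complementarity products, which is at most $2\bar n\mu$.
\end{proof}

\subsection{Main algorithm}\label{sec:alg}

Algorithm~\ref{alg:solve} takes either a balancing vector $g$ or the symbol $\bot$. In the second case it calls \textsc{Labels}, which in turn calls \textsc{Solve} only with balancing vectors. The recursion therefore has two levels.

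\begin{algorithm}[!ht]
\caption{Main algorithm}\label{alg:solve}
\begin{algorithmic}[1]
\Procedure{Solve}{$A,b,c,\epsilon,g$} \Comment{Theorem~\ref{thm:solve}}
\State Replace every entry of $A$ of magnitude below $\epsilon/(16n)$ by zero.
\State If $g=\bot$, pass to the oriented instance. \Comment{Lemma~\ref{lem:orient}}
\State Form $\bar A$ and the starting state $(x,y,s,\mu)$; extend $g$ if $g\ne\bot$. \Comment{Lemma~\ref{lem:init}}
\While{$2\bar n\mu>\epsilon/2$}
\State $\widehat A\gets\bar A\diag(x)$.
\State $\widehat g\gets g$ if $g\ne\bot$, and $\widehat g\gets\Call{Labels}{\widehat A}$ otherwise. \Comment{Theorem~\ref{thm:labels}}
\State Build an approximator $R$ for $\widehat A$ from $\widehat g$. \Comment{Lemma~\ref{lem:approx}}
\State $(x,y,s)\gets\Call{LongStep}{\bar A,R,x,y,s,\mu}$; $\mu\gets3\mu/5$. \Comment{Theorem~\ref{thm:step}}
\EndWhile
\State \Return the pair recovered by Lemmas~\ref{lem:init}(c) and~\ref{lem:orient}.
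\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Primal-dual guarantee]\label{thm:solve}
Let $A\in\R^{d\times n}$ be two-sparse, and let $W\ge2$ bound the absolute values of the entries of $A,b,c$. Let $0<\epsilon\le1$, $0<\zeta<1/2$, and $L:=\log((n+d)W/\epsilon)$.
\begin{itemize}
\item[(a)] Suppose that $A$ is oriented and $g\in[1/W,W]^d$ balances $A$. With probability at least $1-\zeta$, Algorithm~\ref{alg:solve} returns a pair with gap at most $\epsilon$ in time $(n+d)\poly(L,\log(1/\zeta))$.
\item[(b)] The same guarantee holds for every two-sparse $A$ when $g=\bot$.
\item[(c)] A pair with gap at most $\epsilon$ can be found with certainty in expected time $(n+d)\poly(L)$.
\end{itemize}
\end{theorem}
\begin{proof}
Deleting the small entries changes each of $\cP$ and $\cD$ by at most $\epsilon/8$. It also preserves balance. Suppose that all calls to Lemma~\ref{lem:graph} succeed. Then Theorem~\ref{thm:step} keeps the triple $\mu$-centered, the loop runs $O(L)$ times, and Lemmas~\ref{lem:init}(c) and~\ref{lem:orient} give a final gap of at most $\epsilon/2+\epsilon/4$.

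To apply the subroutines, we bound the iterates. Let $(x^0,s^0)$ be the starting pair. Feasibility gives $\langle x-x^0,s-s^0\rangle=0$, so
\[
 \langle x,s^0\rangle+\langle x^0,s\rangle=\langle x,s\rangle+\langle x^0,s^0\rangle\le4\bar n\mu_0.
\]
Together with $x^0s^0\ge\mu_0\one$, this gives $x\le4\bar nx^0$ and $s\le4\bar ns^0$. Inside the loop we have $\mu>\epsilon/(4\bar n)$, and hence $x\ge\mu/s\ge\epsilon/(16\bar n^2s^0)$. Thus $\widehat A$ is $\Gamma$-regular for a known $\Gamma$ with $\log\Gamma=O(L)$.

{\bf Proof of Part (a).}
Scaling columns preserves balance, so the extended $g$ is a $1$-labeling of every $\widehat A$. Its entries lie in $[e^{-O(L)},e^{O(L)}]$, because the small entries of $A$ were deleted. Use Lemma~\ref{lem:approx} with failure probability $\zeta/O(L)$. It gives a $K$-approximator with $K=\poly(L,\log(1/\zeta))$. By that lemma and Theorem~\ref{thm:step}, each iteration takes $(n+d)\poly(L,\log(1/\zeta))$ time.

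{\bf Proof of Part (b).}
By Theorem~\ref{thm:labels}, each call to \textsc{Labels} returns an $O(L)$-labeling with entries in $[1,e^{O(L)}]$. It makes $O(L^2)$ calls covered by Part~(a), each of size $O(n+d)$ and with parameter $L$ larger by at most a constant factor. Give each of these calls failure probability $\zeta/O(L^3)$. The rest of the argument is that of Part~(a).

{\bf Proof of Part (c).}
Run Part~(b) with $\zeta=1/3$. Abort if the time bound is exceeded or an operation is undefined. Check the two box constraints and the gap in $O(n+d)$ time, and restart with fresh randomness on failure. The expected number of runs is at most $3/2$.
\end{proof}

\subsection{The LP guarantee}\label{sec:lp}

A large penalty on the residual turns a bounded-box program into the form of Eq.~\eqref{eq:pd}.

\begin{theorem}[Formal version of Theorem~\ref{thm:lp_informal}]\label{thm:lp}
Let $A\in\R^{d\times n}$ be two-sparse, and let $W\ge2$ bound the absolute values of the entries of $A,b,c,\ell,u$. Suppose that $\OPT:=\min\{c^\top x:Ax=b,\ \ell\le x\le u\}$ is feasible, and let $0<\epsilon\le1$. In expected $(n+d)\poly\log((n+d)W/\epsilon)$ operations, one can compute $x_{\rm out}$ with
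\[
 \ell\le x_{\rm out}\le u,\qquad\|Ax_{\rm out}-b\|_1\le\epsilon,\qquad c^\top x_{\rm out}\le\OPT+\epsilon.
\]
\end{theorem}
\begin{proof}
Let $c':=(u-\ell)c$ and $M:=(\|c'\|_1+1)/\epsilon$. Apply Theorem~\ref{thm:solve}(c) to the instance
\[
 \big(MA\diag(u-\ell),\ M(b-A\ell),\ c'\big),
\]
whose entries are bounded by $\poly(nW/\epsilon)$. Let $z$ be its primal output, and set $x_{\rm out}:=\ell+(u-\ell)z$. Write an optimal point as $\ell+(u-\ell)z^*$ with $z^*\in[0,1]^n$. We have
\[
 \langle c',z\rangle+M\|Ax_{\rm out}-b\|_1=\cP(z)\le\cP(z^*)+\epsilon=\langle c',z^*\rangle+\epsilon,
\]
where the second step uses the gap, and the third uses feasibility of $z^*$. Dropping the penalty proves the objective bound. Since $\langle c',z^*-z\rangle\le\|c'\|_1$, the same inequality gives $M\|Ax_{\rm out}-b\|_1\le\|c'\|_1+1=M\epsilon$.
\end{proof}

If $A$ has no zero row, then $d\le2n$, which gives Theorem~\ref{thm:lp_informal}.

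\subsection{Convex costs}\label{sec:convex}

We repeatedly replace each cost by a piecewise linear model. Such reductions go back to Hochbaum and Shanthikumar~\cite{hs90}.

\begin{theorem}[Formal version of Theorem~\ref{thm:convex_informal}]\label{thm:convex}
Let $A,b,W,\epsilon$ be as in Theorem~\ref{thm:solve}, and let $f_1,\ldots,f_n:\R\to\R$ be convex and $W$-Lipschitz. Both problems in Theorem~\ref{thm:convex_informal} can be solved to additive error $\epsilon$ in expected time $(n+d)\poly(L)$.
\end{theorem}
\begin{proof}
Set $\eta:=\epsilon/(8nW)$, and let $t_e$ be the current argument of $f_e$. Let $\widehat f_e$ interpolate $f_e$ linearly between the knots $t_e$ and $t_e\pm2^k\eta$, for $0\le k\le\lceil\log_2(4W/\eta)\rceil$. The knots cover every feasible argument, and $\widehat f_e\ge f_e$ between them. For $|\Delta|\le4W$, we have
\begin{equation}\label{eq:model}
 \widehat f_e(t_e+\Delta/2)\le\tfrac12f_e(t_e)+\tfrac12f_e(t_e+\Delta)+W\eta.
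\end{equation}
Indeed, if $|\Delta|\ge\eta$, then $t_e+\Delta/2$ lies between two consecutive knots on the segment from $t_e$ to $t_e+\Delta$. At these knots $f_e$ lies below the chord of that segment. If $|\Delta|<\eta$, the Lipschitz bound gives Eq.~\eqref{eq:model}.

Move to a point that minimizes the model objective within $nW\eta$. Apply Eq.~\eqref{eq:model} at the midpoint of the current point and an optimum. An error $G$ then becomes at most $G/2+2nW\eta=G/2+\epsilon/4$. The initial error is $\poly(nW)$, so $O(L)$ rounds suffice.

Each model problem is a two-sparse instance with $O(nL)$ columns and entries bounded by $\poly(nW)$. In the flow form, split $[0,1]$ at the knots. A piece of length $l$ and slope $m$ becomes a column $la_e$ of cost $lm$. By convexity it is optimal to fill the pieces in order, so the model problem is that of minimizing $\cP$. In the potential form, write $\widehat f_e(t)$ as an affine function plus terms $\lambda(t-\tau)_+$ with $0\le\lambda\le2W$. Each term becomes a column $\lambda a_e$ of cost $\lambda\tau$, and the model objective is a constant minus $\cD$. Theorem~\ref{thm:solve}(c) solves both.
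\end{proof}

\section{Long step with a sparse approximator}\label{sec:step}

Section~\ref{sec:step_main} states the guarantee. In Section~\ref{sec:repair}, we turn an approximate kernel vector into an exact one. In Section~\ref{sec:lift}, we rewrite the constraints with few variables each. In Section~\ref{sec:step_proof}, we pose the step as a monotone problem and prove the guarantee.

\subsection{Main statement}\label{sec:step_main}

\begin{theorem}[LongStep]\label{thm:step}
Let $(x,y,s)$ be $\mu$-centered for a standard-form program with matrix $\bar A$ and $n$ variables. Suppose that $A:=\bar A\diag(x)$ is $\Gamma$-regular and that $R$ is a $K$-approximator for $A$. Then Algorithm~\ref{alg:step} deterministically returns a $(3\mu/5)$-centered triple in time $n\poly(K,\log\Gamma)$.
\end{theorem}

Throughout this section, $A$ and $R$ are as in the theorem, $B:=RA$, and $H:=\lceil\log_2n\rceil+1$. The matrix $B$ has at most $Kn$ nonzeros.

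\subsection{Repairing feasibility}\label{sec:repair}

The next lemma is the residual-halving argument used for undirected flows~\cite{she13}. The loops absorb the last residual exactly.

\begin{lemma}[Repair]\label{lem:repair}
Given $\bar h\in\R^n$, one can compute $h$ with $Ah=0$ and $\|h-\bar h\|_\infty\le3K\|B\bar h\|_\infty$ in time $n\poly(K,\log\Gamma)$.
\end{lemma}
\begin{proof}
First let $r$ satisfy $\|Rr\|_\infty\le\beta$. We find $h'$ with $\|h'\|_\infty\le K\beta$ and $\|R(r-Ah')\|_\infty\le\beta/2$. Run Lemma~\ref{lem:mw} with two experts per row of $B$, one for each sign. A distribution on the experts defines a signed vector $w$ on the rows. Respond with $h_t:=K\beta\sign(B^\top w)$, and use the payoffs $\pm(Rr-Bh_t)$. These have magnitude at most $(K+1)\beta$. Let $h^*$ be given by Definition~\ref{def:approx}(c). We have
\[
 \langle w,Rr-Bh_t\rangle\le\langle w,Rr-Bh^*\rangle=0,
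\]
where the first step uses $\|h^*\|_\infty\le K\beta$ and the choice of $h_t$, and the second uses $Ah^*=r$. After $O(K^2\log(Kn))$ rounds, the average response is the required $h'$.

Start with $r:=-A\bar h$ and $\beta_0:=\|B\bar h\|_\infty$. Apply this procedure $J:=\lceil3\log_2\Gamma\rceil$ times, halving $\beta$ and updating the residual each time. The corrections have total $\ell_\infty$ norm at most $2K\beta_0$. By Definition~\ref{def:approx}(c), the last residual equals $Ah''$ for some $\|h''\|_\infty\le K2^{-J}\beta_0$. Its entries therefore have magnitude at most $\Gamma^2K2^{-J}\beta_0$. Cancel each entry with a loop in its row. This changes each coordinate by at most $\Gamma^3K2^{-J}\beta_0\le K\beta_0$.
\end{proof}

\subsection{Lifting to bounded degree}\label{sec:lift}

A row of $B$ may have many nonzeros. We compute it by a tree of weighted averages, so that errors add only along the depth.

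For each row $S$, take a rooted tree of depth between one and $H$ whose leaves are the nonzero positions of that row. Each nonleaf has two children, except that a row with one nonzero has a root with one child. Let $m_\tau$ be the sum of $|B_{Se}|$ over the leaves $e$ below a node $\tau$. Assign
\[
 \val(\tau):=\begin{cases}\sign(B_{Se})h_e&\text{if $\tau$ is the leaf $e$},\\0&\text{if $\tau$ is the root},\\q_\tau&\text{otherwise},\end{cases}
\]
where $q_\tau$ is a new variable. For each nonleaf $\tau$, define the linear form
\[
 (Ch+C'q)_\tau:=\sum_{\tau'\text{ child of }\tau}\frac{m_{\tau'}}{m_\tau}\val(\tau')-\val(\tau).
\]
There are at most $Kn$ forms and at most $Kn$ new variables. Each form has at most three terms, each variable occurs in at most $K$ forms, and all coefficients lie in $[-1,1]$.

\begin{lemma}[Lifting]\label{lem:lift}
The following statements hold for every $\eta\ge0$.
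\begin{itemize}
\item[(a)] If $\|Ch+C'q\|_\infty\le\eta$, then $\|Bh\|_\infty\le H\eta$.
\item[(b)] Suppose that $\|C'^\top\pi\|_\infty\le\eta$. Set $p_S:=\pi_\tau/m_\tau$, where $\tau$ is the root for row $S$. Then $\|C^\top\pi-B^\top p\|_\infty\le KH\eta$.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
Over the nonleaves of one tree, the sum $\sum_\tau m_\tau(Ch+C'q)_\tau$ telescopes to $(Bh)_S$. The weights $m_\tau$ at each depth sum to at most one, by Definition~\ref{def:approx}(b).

{\bf Proof of Part (b).}
If a nonleaf $\tau$ has parent $\tau_0$, then $(C'^\top\pi)_\tau=(m_\tau/m_{\tau_0})\pi_{\tau_0}-\pi_\tau$. Hence
\[
 |\pi_\tau-m_\tau p_S|\le\eta+\frac{m_\tau}{m_{\tau_0}}|\pi_{\tau_0}-m_{\tau_0}p_S|.
\]
Induction from the root gives $|\pi_\tau-m_\tau p_S|\le H\eta$. A leaf $e$ with parent $\tau$ contributes $B_{Se}\pi_\tau/m_\tau$ to $(C^\top\pi)_e$. This differs from $B_{Se}p_S$ by at most $H\eta$, because $|B_{Se}|\le m_\tau$. At most $K$ rows contribute to each $e$.
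\end{proof}

\subsection{The monotone problem}\label{sec:step_proof}

Set $\sigma:=xs/\mu$, so that $\sigma\ge\one$ and $\langle\one,\sigma\rangle\le2n$. Fix
\[
 \theta:=1/8,\qquad\nu:=3/4,\qquad\rho:=1/200,\qquad\eta:=\rho/(5KH).
\]
The new primal point will be close to $x(\theta\one+\xi)$ for some $\xi\ge0$. Use the nonnegative variables $z=(\xi,q^+,q^-,\pi^+,\pi^-)$, and write $q:=q^+-q^-$, $\pi:=\pi^+-\pi^-$, and $h:=\xi-(1-\theta)\one$. Define
\begin{equation}\label{eq:operator}
 F_\xi:=\sigma+C^\top\pi-\frac{\nu}{\theta\one+\xi},\qquad
 F_{q^\pm}:=\pm C'^\top\pi,\qquad
 F_{\pi^\pm}:=\mp(Ch+C'q).
\end{equation}

\begin{algorithm}[!ht]
\caption{\textsc{LongStep}}\label{alg:step}
\begin{algorithmic}[1]
\Procedure{LongStep}{$\bar A,R,x,y,s,\mu$} \Comment{Theorem~\ref{thm:step}}
\State Form $B,C,C'$ and the operator $F$ of Eq.~\eqref{eq:operator}.
\State $\bar z\gets\Call{LocalSolve}{F,\eta}$; read $\bar\xi,\bar q,\bar\pi,\bar h$ from $\bar z$. \Comment{Theorem~\ref{thm:local}}
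\State Repair $\bar h$ to a vector $h^\circ$ with $Ah^\circ=0$. \Comment{Lemma~\ref{lem:repair}}
\State Compute $p$ from $\bar\pi$, and set $w\gets(1-\theta)\mu R^\top p$. \Comment{Lemma~\ref{lem:lift}(b)}
\State \Return $(x(\one+h^\circ),\ y-w,\ s+\bar A^\top w)$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
We first check the hypotheses of Theorem~\ref{thm:local}. The dimension $N$ satisfies $n\le N\le5Kn$. The map $F$ is the sum of a constant, a skew-symmetric linear map, and a coordinatewise increasing map with Lipschitz constant $\nu/\theta^2=48$. Each component depends on at most $3K$ variables, and each variable affects at most $3K$ components. The linear coefficients lie in $[-1,1]$. Thus $F$ is $(3K,3K+48)$-local in the sense of Definition~\ref{def:local}.

Let $z^\circ$ have $\xi=(1-\theta)\one$ and all other blocks zero. Then $F(z^\circ)=(\sigma-\nu\one,0)\ge0$ and $\langle F(z^\circ),z^\circ\rangle\le2n$. Theorem~\ref{thm:local} therefore applies. With Lemma~\ref{lem:repair}, it gives the stated running time.

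\paragraph{Consequences of the averaged solution.}
Theorem~\ref{thm:local}(a) gives
\[
 \|C\bar h+C'\bar q\|_\infty\le\eta,\qquad\|C'^\top\bar\pi\|_\infty\le\eta,\qquad
 \sigma+C^\top\bar\pi\ge\frac\nu{\theta\one+\bar\xi}-\eta\one,
\]
where the last bound also uses Jensen's inequality for $t\mapsto1/t$. By Lemmas~\ref{lem:lift} and~\ref{lem:repair} and the choice of $\eta$,
\begin{equation}\label{eq:errors}
 \|h^\circ-\bar h\|_\infty\le\rho,\qquad\|B^\top p-C^\top\bar\pi\|_\infty\le\rho,\qquad
 \sigma+B^\top p\ge\frac\nu{\theta\one+\bar\xi}-\rho\one.
\end{equation}
For every $z\ge0$, the skew-symmetric terms cancel in $\langle F(z),z\rangle$. This leaves
\[
 \langle F(z),z\rangle=\langle\sigma,\xi\rangle+(1-\theta)\langle\one,C^\top\pi\rangle-\nu\sum_{e=1}^n\frac{\xi_e}{\theta+\xi_e}.
\]
The last sum is at most $n$. Theorem~\ref{thm:local}(b) and $\eta N\le\rho n$ now give
\begin{equation}\label{eq:avg_gap}
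 \langle\sigma,\bar\xi\rangle+(1-\theta)\langle\one,C^\top\bar\pi\rangle\le(\nu+\rho)n.
\end{equation}

\paragraph{Feasibility and products.}
Let $(x^+,y^+,s^+)$ be the output. The primal equation holds because $Ah^\circ=0$, and the dual equation holds by construction. Put $\sigma^+:=xs^+/\mu=\sigma+(1-\theta)B^\top p$. We have
\[
 \sigma^+=\theta\sigma+(1-\theta)(\sigma+B^\top p)\ge\frac{(1-\theta)\nu}{\theta\one+\bar\xi},\qquad
 \one+h^\circ\ge(1-\rho/\theta)(\theta\one+\bar\xi).
\]
The first bound uses Eq.~\eqref{eq:errors} and $\theta\sigma\ge\rho\one$. The second uses Eq.~\eqref{eq:errors} and $\one+\bar h=\theta\one+\bar\xi\ge\theta\one$. Hence $x^+,s^+>0$, and
\[
 x^+s^+/\mu=(\one+h^\circ)\sigma^+\ge\frac{24}{25}\cdot\frac78\cdot\frac34\,\one\ge\frac35\,\one.
\]

\paragraph{Duality gap.}
We have
\begin{align*}
 \langle x^+,s^+\rangle/\mu
 &=\langle\sigma,\one+h^\circ\rangle+(1-\theta)\langle\one,B^\top p\rangle\\
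 &\le(\theta+\rho)\langle\sigma,\one\rangle+\langle\sigma,\bar\xi\rangle+(1-\theta)\langle\one,C^\top\bar\pi\rangle+\rho n\\
 &\le(2\theta+\nu+4\rho)n\le\frac65n.
\end{align*}
The first step uses $Bh^\circ=0$. The second uses Eq.~\eqref{eq:errors}. The third uses $\langle\sigma,\one\rangle\le2n$ and Eq.~\eqref{eq:avg_gap}. Since $6n/5=2n\cdot3/5$, the output is $(3\mu/5)$-centered.
\end{proof}

\section{Event-driven monotone solver}\label{sec:local}

Section~\ref{sec:local_main} describes the solver. In Section~\ref{sec:rounding}, we show that a lookahead step pays for its rounding error. In Sections~\ref{sec:potential} and~\ref{sec:events}, one potential function bounds both the error and the number of updates.

\subsection{Main data structure}\label{sec:local_main}

\begin{definition}[Local operator]\label{def:local}
Let $\Delta,\Lambda\ge1$. A map $F:\R_{\ge0}^N\to\R^N$ is \emph{$(\Delta,\Lambda)$-local} if the following hold.
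\begin{itemize}
\item[(a)] For all $z,z'\ge0$, $\langle F(z)-F(z'),z-z'\rangle\ge0$ and $\|F(z)-F(z')\|_2\le\Lambda\|z-z'\|_2$.
\item[(b)] Each component depends on at most $\Delta$ variables, and each variable affects at most $\Delta$ components. These dependencies are given, and one component can be evaluated in $O(\Delta)$ time.
\end{itemize}
\end{definition}

\begin{theorem}[LocalSolve]\label{thm:local}
Let $F$ be $(\Delta,\Lambda)$-local and $0<\eta\le1$. Suppose that some $z^\circ\in[0,1]^N$ satisfies $F(z^\circ)\ge0$ and $\langle F(z^\circ),z^\circ\rangle\le2N$. Algorithm~\ref{alg:local} generates a piecewise constant path $z:[0,T]\to\R_{\ge0}^N$ and returns its average, with the following guarantees.
\begin{itemize}
\item[(a)] For every $i\in[N]$, $\frac1T\int_0^TF_i(z(t))\,\mathrm dt\ge-\eta$.
\item[(b)] We have $\frac1T\int_0^T\langle F(z(t)),z(t)\rangle\,\mathrm dt\le\eta N$.
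\item[(c)] The running time is $N\poly(\Delta,\Lambda,1/\eta,\log(2N))$.
\end{itemize}
\end{theorem}

Set
\[
 T:=\frac2\eta\log\frac{20N}\eta,\qquad\delta:=\sqrt{\frac\eta{720\Lambda T}},\qquad
 \vartheta_k:=2\log(1+k\delta)\quad(k\ge0).
\]
The state is a vector $v\in\R^N$ and integer levels $k_i\ge0$, all initially zero. The levels determine
\begin{equation}\label{eq:dynamics}
 \widehat z_i:=(1+k_i\delta)^2-1,\qquad z:=\widehat z+\frac1{2\Lambda}F(\widehat z)_-,\qquad
 \frac{\mathrm dv}{\mathrm dt}=-F(z).
\end{equation}
Thus $v$ moves linearly between level changes. An \emph{up event} raises $k_i$ by one when $v_i$ reaches $\vartheta_{k_i+2}$. A \emph{down event} lowers $k_i$ by one when $k_i\ge1$ and $v_i$ reaches $\vartheta_{k_i}$. Just after either event, $v_i=\vartheta_{k_i+1}$ for the new level.

\begin{algorithm}[!ht]
\caption{\textsc{LocalSolve}}\label{alg:local}
\begin{algorithmic}[1]
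\Procedure{LocalSolve}{$F,\eta$} \Comment{Theorem~\ref{thm:local}}
\State Set $v\gets0$ and $k\gets0$; compute $\widehat z,F(\widehat z),z,F(z)$. \Comment{Eq.~\eqref{eq:dynamics}}
\State Store the next event time of every coordinate in a heap.
\While{the earliest event, at coordinate $i$, occurs before time $T$}
\State Change $k_i$ and $\widehat z_i$.
\State Recompute the affected entries of $F(\widehat z)$, then of $z$, then of $F(z)$.
\State For $i$ and each affected coordinate $j$, update $v_j$, $\int z_j$, and the event time.
\EndWhile
\State \Return $\frac1T\int_0^Tz(t)\,\mathrm dt$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

The values $v_j$ and $\int z_j$ are stored with a time stamp. They are advanced, at their old rates, only when coordinate $j$ is affected. Simultaneous events are processed one at a time. One event affects $O(\Delta^2)$ coordinates and costs $O(\Delta^3+\Delta^2\log(2N))$.

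\subsection{Rounding and lookahead}\label{sec:rounding}

For the analysis, define $M_i:=\max\{1,e^{v_i}\}$, $\psi_i:=M_i-1$, and $M:=\sum_iM_i$. The event rules keep $\sqrt{M_i}$ between $1+k_i\delta$ and $1+(k_i+2)\delta$. Therefore
\begin{equation}\label{eq:rounding}
 0\le\psi_i-\widehat z_i\le4\delta\sqrt{M_i}.
\end{equation}
Because $\widehat z$ rounds $\psi$ downward, only negative components of $F$ cause an error. These are the components that the lookahead responds to.

\begin{lemma}[Instantaneous error]\label{lem:error}
At every time,
\[
 \langle F(z),z-\psi\rangle\le-\frac{\|F(z)_-\|_2^2}{18\Lambda}+72\Lambda\delta^2M.
\]
\end{lemma}
\begin{proof}
Let $G:=F(\widehat z)_-$. The Lipschitz bound gives $\|F(z)-F(\widehat z)\|_2\le\|G\|_2/2$. In particular, $\|F(z)_-\|_2\le3\|G\|_2/2$. We have
\[
 \langle F(z),z-\widehat z\rangle=\frac{\langle F(z),G\rangle}{2\Lambda}\le-\frac{\|G\|_2^2}{4\Lambda}\le-\frac{\|F(z)_-\|_2^2}{9\Lambda},
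\]
where the second step uses $\langle F(\widehat z),G\rangle=-\|G\|_2^2$ and the Lipschitz bound. We also have
\[
 \langle F(z),\widehat z-\psi\rangle\le4\delta\|F(z)_-\|_2\sqrt M\le\frac{\|F(z)_-\|_2^2}{18\Lambda}+72\Lambda\delta^2M,
\]
where the first step uses Eq.~\eqref{eq:rounding} and Cauchy--Schwarz, and the second uses AM--GM. Add the two bounds.
\end{proof}

\subsection{The potential}\label{sec:potential}

Let $\Psi(t):=e^t-1-t$ for $t\ge0$ and $\Psi(t):=0$ for $t<0$. Then $\Psi\ge0$ and $\Psi'(v_i)=\psi_i$.

\begin{lemma}[Mass and dissipation]\label{lem:mass}
On any interval $[0,t_0]\subseteq[0,T]$ containing finitely many events,
\[
 M\le10NT,\qquad\int_0^{t_0}\|F(z)_-\|_2^2\,\mathrm dt\le90\Lambda NT.
\]
\end{lemma}
\begin{proof}
Define $U:=\sum_i(\Psi(v_i)-z_i^\circ v_i+2)$. If $v_i\ge0$, its summand is at least $e^{v_i}+1-2v_i\ge e^{v_i}/2$. If $v_i<0$, the summand is at least two. Thus $M\le2U$. Between events,
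\begin{align*}
 \frac{\mathrm dU}{\mathrm dt}
 &=\langle F(z),z^\circ-z\rangle+\langle F(z),z-\psi\rangle\\
 &\le\langle F(z^\circ),z^\circ-z\rangle+\langle F(z),z-\psi\rangle\\
 &\le2N+144\Lambda\delta^2U-\frac{\|F(z)_-\|_2^2}{18\Lambda}.
\end{align*}
The first step uses Eq.~\eqref{eq:dynamics}. The second uses monotonicity. The third uses $F(z^\circ)\ge0$, $z\ge0$, the hypothesis on $z^\circ$, and Lemma~\ref{lem:error}.

The function $U$ is continuous across events, $U(0)=2N$, $T\ge1$, and $144\Lambda\delta^2T\le1/5$. Gr\"onwall's inequality gives $U\le e^{1/5}\cdot4NT\le5NT$, which proves the first claim. Integrating the differential inequality and using $U\ge0$ gives
\[
 \frac1{18\Lambda}\int_0^{t_0}\|F(z)_-\|_2^2\,\mathrm dt\le2N+2NT+NT\le5NT.\qedhere
\]
\end{proof}

\subsection{Counting events}\label{sec:events}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
{\bf Proof of Part (c).}
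Between an up event at $i$ and the preceding event at $i$, or the start, $\sqrt{M_i}$ increases by at least $\delta$. Its rate of increase is at most $\sqrt{M_i}\,F_i(z)_-/2$. On any interval covered by Lemma~\ref{lem:mass}, the number of up events is therefore at most
\[
 \frac1{2\delta}\int\sum_{i=1}^N\sqrt{M_i}\,F_i(z)_-\,\mathrm dt
 \le\frac1{2\delta}\Big(\int M\,\mathrm dt\Big)^{1/2}\Big(\int\|F(z)_-\|_2^2\,\mathrm dt\Big)^{1/2}
 \le\frac{15N\sqrt{\Lambda T^3}}\delta.
\]
The first step uses Cauchy--Schwarz, and the second uses Lemma~\ref{lem:mass}. Levels start at zero and stay nonnegative, so there are no more down events than up events. The bound holds for every finite prefix of the event sequence. Hence the process reaches time $T$ after $O(N\Lambda T^2/\sqrt\eta)$ events. Multiplying by the cost of one event proves Part~(c).

{\bf Proof of Part (a).}
We have
\[
 -\int_0^TF_i(z)\,\mathrm dt=v_i(T)\le\log(10NT)\le\eta T,
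\]
where the second step uses $e^{v_i}\le M$ and Lemma~\ref{lem:mass}, and the third uses the choice of $T$.

{\bf Proof of Part (b).}
The derivative of $\sum_i\Psi(v_i)$ is $-\langle F(z),\psi\rangle$. This sum starts at zero and stays nonnegative, so $\int_0^T\langle F(z),\psi\rangle\,\mathrm dt\le0$. Consequently,
\[
 \int_0^T\langle F(z),z\rangle\,\mathrm dt\le\int_0^T\langle F(z),z-\psi\rangle\,\mathrm dt\le720\Lambda\delta^2NT^2=\eta NT,
\]
where the second step uses Lemmas~\ref{lem:error} and~\ref{lem:mass}, and the third uses the choice of $\delta$.
\end{proof}

\section{Approximators for networks with gains}\label{sec:labels}

In Section~\ref{sec:to_approx}, we turn a labeling into an approximator. In Section~\ref{sec:minimizers}, we show that near-minimizers of $\cE$ are labelings. In Sections~\ref{sec:box} and~\ref{sec:compute}, we compute one by solving balanced instances.

Throughout, $A\in\R^{d\times n}$ is $\Gamma$-regular and $\cE(w)=\|A^\top w\|_1$. The loops and the bound on the entries give
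\begin{equation}\label{eq:range}
 \|w\|_\infty/\Gamma\le\cE(w),\qquad \cE(w)\le\Gamma^2\|w\|_\infty\quad\text{if }w\ge0.
\end{equation}

\subsection{From labelings to approximators}\label{sec:to_approx}

The function $\Phi_g$ is the $\ell_1$ energy of an ordinary graph with one extra vertex. We apply Lemma~\ref{lem:graph} to that graph.

\begin{lemma}[Approximator]\label{lem:approx}
Let $g\in[1/\Gamma,\Gamma]^d$ be a $\kappa$-labeling of $A$, where $\kappa\ge1$. With probability at least $1-\zeta$, one can compute a $K$-approximator for $A$ with $K=\kappa\poly\log(\Gamma/\zeta)$ in time $n\poly\log(\Gamma/\zeta)$.
\end{lemma}
\begin{proof}
Use the vertex set $[d]\cup\{0\}$. For each column, add the edges $\{i,j\}$, $\{i,0\}$, and $\{j,0\}$ with capacities $\min\{P_e,Q_e\}$, $(P_e-Q_e)_+$, and $(Q_e-P_e)_+$. Omit edges of capacity zero, which leaves at most $2n$ edges. With $\varphi_0:=0$, the sum over the edges of capacity times the absolute difference of $\varphi$ equals $\Phi_g(\varphi)$.

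The loops join every vertex to $0$ with capacity at least $\Gamma^{-2}$. Hence $\Phi_g(\varphi)\ge\|\varphi\|_\infty/\Gamma^2$. Round each capacity up to a multiple of $1/(2n\Gamma^2)$. The rounded energy $\Phi'$ satisfies
\[
 \Phi_g(\varphi)\le\Phi'(\varphi)\le\Phi_g(\varphi)+2\|\varphi\|_\infty/\Gamma^2\le3\Phi_g(\varphi).
\]
After scaling, the capacities are integers bounded by $\Gamma^{O(1)}$. Apply Lemma~\ref{lem:graph}. Replace each set containing $0$ by its complement, and discard empty sets. This preserves $\cut(S)$ and $|f(S)|$, and each vertex now lies in at most $2K_0$ sets. Let $R$ have the rows $(g\chi_S)^\top/\cut(S)$, and set $K:=4\kappa K_0$.

The columns of $R$ have at most $2K_0$ nonzeros, and those of $RA$ have at most $4K_0$. Row $S$ of $RA$ has $\ell_1$ norm $\cE(g\chi_S)/\cut(S)$. This is positive by Eq.~\eqref{eq:range}, and it is at most one because $\cE(g\chi_S)\le\Phi'(\chi_S)=\cut(S)$.

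Finally, let $r\in\R^d$ and $\beta:=\|Rr\|_\infty$. Put demand $g_vr_v$ at each $v\in[d]$ and the opposite of their sum at $0$. By Lemma~\ref{lem:graph}(b), this demand can be routed with congestion $K_0\beta$. For every $w=g\varphi$, we have
\[
 \langle r,w\rangle=\langle gr,\varphi\rangle\le K_0\beta\,\Phi'(\varphi)\le3\kappa K_0\beta\,\cE(w)\le K\beta\|A^\top w\|_1.
\]
The second step pairs the flow with $\varphi$, and the third uses the labeling property. The right side is the support function of the compact convex set $\{Ah:\|h\|_\infty\le K\beta\}$. That set therefore contains $r$, which proves Definition~\ref{def:approx}(c).
\end{proof}

\subsection{Near-minimizers are labelings}\label{sec:minimizers}

Orientation makes $\cE$ submodular on the lattice $\R^d$.

\begin{lemma}[Lattice inequality]\label{lem:lattice}
For all $w,w'\in\R^d$, $\cE(w\vee w')+\cE(w\wedge w')\le\cE(w)+\cE(w')$.
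\end{lemma}
\begin{proof}
Fix a column. If $w-w'$ has the same sign at $i$ and $j$, both sides have the same two terms. Otherwise, say $w_i\ge w'_i$ and $w_j\le w'_j$. Then $a_e^\top(w\vee w')$ and $a_e^\top(w\wedge w')$ lie in $[a_e^\top w',a_e^\top w]$, and their sum equals the sum of the endpoints. Convexity of the absolute value gives the claim.
\end{proof}

Set $J:=\lceil4\log_2\Gamma\rceil$ and $\OPT_\infty:=\min_{w\ge\one}\cE(w)$. The next proof truncates a test vector by multiples of $g$. Near-optimality of $g$ implies that truncation barely increases the energy.

\begin{lemma}[Near-minimizers]\label{lem:minimizer}
If $g\ge\one$ and $\cE(g)\le\OPT_\infty+1/\Gamma$, then $g$ is a $(4J+7)$-labeling of $A$.
\end{lemma}
\begin{proof}
We have $\Phi_g(\varphi)\le\Phi_g(\varphi_+)+\Phi_g(\varphi_-)$. Since $A$ is oriented, we also have $\cE(g\varphi)=\cE(g\varphi_+)+\cE(g\varphi_-)$. It therefore suffices to treat $\varphi\ge0$ with $\|\varphi\|_\infty=1$. Put $w:=g\varphi$, so that $\cE(w)\ge1/\Gamma$ by Eq.~\eqref{eq:range}.

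Let $0<\lambda\le1$. The vector $(w\vee\lambda g)/\lambda$ is at least $\one$. Hence $\cE(w\vee\lambda g)\ge\cE(\lambda g)-\lambda/\Gamma$. Write $\underline\varphi_e:=\min\{\varphi_i,\varphi_j\}$. We have
\begin{equation}\label{eq:weak}
 \lambda\sum_{e:\underline\varphi_e\ge\lambda}|P_e-Q_e|\le\cE(w\wedge\lambda g)\le\cE(w)+\lambda/\Gamma\le2\cE(w).
\end{equation}
The first step holds because $w\wedge\lambda g$ agrees with $\lambda g$ at both ends of these columns. The second uses Lemma~\ref{lem:lattice} and the preceding bound. The third uses $\cE(w)\ge1/\Gamma$.

Every $t\in[0,1]$ is at most $2^{-J}$ plus the sum of those $\lambda\in\{1,1/2,\ldots,2^{-J}\}$ with $\lambda\le t$. Summing Eq.~\eqref{eq:weak} over these values of $\lambda$ gives
\begin{equation}\label{eq:hardy}
 \sum_{e=1}^n|P_e-Q_e|\,\underline\varphi_e\le2^{-J}\cE(g)+2(J+1)\cE(w)\le(2J+3)\cE(w).
\end{equation}
The last step uses $\cE(g)\le\cE(\one)+1\le2\Gamma^2$ and $2^{-J}\cdot2\Gamma^2\le1/\Gamma$.

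Now fix a column, and assume by symmetry that $P_e\ge Q_e$. Then
\[
 a_e^\top w=(P_e-Q_e)\varphi_i+Q_e(\varphi_i-\varphi_j).
\]
If $\varphi_i\ge\varphi_j$, the contribution of $e$ to $\Phi_g(\varphi)$ equals $a_e^\top w$. Otherwise it equals $2(P_e-Q_e)\underline\varphi_e-a_e^\top w$. In both cases it is at most $|a_e^\top w|+2|P_e-Q_e|\underline\varphi_e$. Sum over $e$ and apply Eq.~\eqref{eq:hardy}.
\end{proof}

\subsection{Minimization in a multiplicative box}\label{sec:box}

Minimizing $\cE$ is itself a problem with gains. Within a factor-two box, however, it has an upper model without gains.

Fix $w>0$. For each column, put $t_e:=a_e^\top w$ and $m_e:=\min\{\alpha_ew_i,\beta_ew_j\}$. Let $k(e):=i$ if $t_e\ge0$ and $k(e):=j$ otherwise. For every $r\in\R^d$,
\begin{equation}\label{eq:split}
 a_e^\top(wr)=t_er_{k(e)}+m_e(r_i-r_j).
\end{equation}
Define
\[
 \cM_w(r):=\sum_{e=1}^n\Big(\big|t_e/2+m_e(r_i-r_j)\big|+|t_e|\,(r_{k(e)}-1/2)\Big).
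\]

\begin{lemma}[Balanced model]\label{lem:box}
Let $g>0$, $\mathcal B:=\{w':g\le w'\le2g\}$, and $w\in\mathcal B$.
\begin{itemize}
\item[(a)] If $wr\in\mathcal B$, then $\cE(wr)\le\cM_w(r)$.
\item[(b)] For every $w^*\in\mathcal B$, some $r$ with $wr\in\mathcal B$ satisfies $\cM_w(r)\le\frac34\cE(w)+\frac14\cE(w^*)$.
\item[(c)] Minimizing $\cM_w(r)$ subject to $wr\in\mathcal B$ is equivalent to maximizing $\cD$ for an oriented instance with $d$ rows, $n$ columns, and a known balancing vector in $[2,4]^d$. Its entries are bounded by $O(\Gamma^2\|w\|_\infty)$.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
We have $r\ge\one/2$. Write the right side of Eq.~\eqref{eq:split} as the sum of $t_e/2+m_e(r_i-r_j)$ and $t_e(r_{k(e)}-1/2)$, and use the triangle inequality.

{\bf Proof of Part (b).}
Let $r^*:=w^*/w\le2\cdot\one$ and $r:=\frac34\one+\frac14r^*$. Then $wr\in\mathcal B$ by convexity. We have
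\[
 \Big|\frac{t_e}2+m_e(r_i-r_j)\Big|
 =\Big|\frac{a_e^\top w^*}4+t_e\Big(\frac12-\frac{r^*_{k(e)}}4\Big)\Big|
 \le\frac{|a_e^\top w^*|}4+|t_e|\Big(\frac12-\frac{r^*_{k(e)}}4\Big).
\]
The first step applies Eq.~\eqref{eq:split} to $r^*$, and the second uses $r^*_{k(e)}\le2$. The other term of $\cM_w(r)$ for this column is $|t_e|(1/4+r^*_{k(e)}/4)$. The terms in $r^*_{k(e)}$ cancel, leaving $\frac14|a_e^\top w^*|+\frac34|t_e|$.

{\bf Proof of Part (c).}
Put $\varrho:=g/(2w)\in[1/4,1/2]^d$. The feasible vectors are $r=\varrho(3\cdot\one+y)$ with $y\in[-1,1]^d$. Use the identity $|t|=2t_+-t$. Then $\cM_w$ becomes an affine function of $y$ plus $\sum_e(\widetilde a_e^\top y-\widetilde c_e)_+$, where
\[
 \widetilde a_e:=2m_e(\varrho_i\chi_i-\varrho_j\chi_j),\qquad
 \widetilde c_e:=-t_e-6m_e(\varrho_i-\varrho_j).
\]
This is a constant minus $\cD(y)$, and $1/\varrho$ balances the columns $\widetilde a_e$. The bound on the entries follows from $m_e,|t_e|\le\Gamma\|w\|_\infty$ and $n\le\Gamma$.
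\end{proof}

\subsection{Computing the labeling}\label{sec:compute}

It remains to move from one box to the next. We raise an upper limit on the labels by a factor two at a time. For $k\ge0$, let $\OPT_k$ be the minimum of $\cE$ over $[1,2^k]^d$.

\begin{lemma}[Doubling the upper limit]\label{lem:doubling}
Let $g\in[1,2^k]^d$ satisfy $\cE(g)\le\OPT_k+\delta$. Then some $w$ with $g\le w\le2g$ satisfies $\cE(w)\le\OPT_{k+1}+3\delta$.
\end{lemma}
\begin{proof}
Let $w^*$ attain $\OPT_{k+1}$, and set $w':=w^*\wedge2g$. The vector $w^*\vee2g$ lies in $[2,2^{k+1}]^d$. By homogeneity, its energy is at least $2\OPT_k\ge\cE(2g)-2\delta$. Lemma~\ref{lem:lattice} gives $\cE(w')\le\OPT_{k+1}+2\delta$.

Now set $w:=w'\vee g$, so that $g\le w\le2g$. The vector $w'\wedge g$ lies in $[1,2^k]^d$, and so has energy at least $\cE(g)-\delta$. Lemma~\ref{lem:lattice} gives $\cE(w)\le\cE(w')+\delta$.
\end{proof}

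\begin{algorithm}[!ht]
\caption{\textsc{Labels}}\label{alg:labels}
\begin{algorithmic}[1]
\Procedure{Labels}{$A$} \Comment{Theorem~\ref{thm:labels}}
\State $g\gets\one$; $\eta\gets3^{-J}/\Gamma$; $I\gets\lceil4\log(2^{J+1}\Gamma^2/\eta)\rceil$.
\For{$k=0,\ldots,J-1$}
\State $w\gets g$.
\For{$I$ iterations}
\State Use \textsc{Solve} to minimize $\cM_w(r)$ over $g\le wr\le2g$ within $\eta/8$. \Comment{Lemma~\ref{lem:box}(c)}
\State $w\gets wr$.
\EndFor
\State $g\gets w$.
\EndFor
\State \Return $g$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Labels]\label{thm:labels}
Let $A\in\R^{d\times n}$ be $\Gamma$-regular. Algorithm~\ref{alg:labels} has the following guarantees.
\begin{itemize}
\item[(a)] It makes $O(\log^2\Gamma)$ calls to \textsc{Solve} and performs $O(n\log^2\Gamma)$ other operations. Each call has $d$ rows, $n$ columns, a supplied balancing vector, and entries and inverse accuracy bounded by $\Gamma^{O(1)}$.
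\item[(b)] If these calls succeed, it returns an $O(\log\Gamma)$-labeling of $A$ with entries in $[1,2^J]$.
\end{itemize}
\end{theorem}
\begin{proof}
{\bf Proof of Part (a).}
Both $I$ and $J$ are $O(\log\Gamma)$. All iterates lie in $[1,2^J]^d$, and $\eta=\Gamma^{-O(1)}$. The claim follows from Lemma~\ref{lem:box}(c).

{\bf Proof of Part (b).}
Fix an outer iteration, and let $G$ be the excess of $\cE(w)$ over the minimum of $\cE$ on the box $g\le w'\le2g$. By Lemma~\ref{lem:box}(a) and~(b), one inner iteration replaces $G$ by at most $3G/4+\eta/8$. Initially $G\le2^J\Gamma^2$ by Eq.~\eqref{eq:range}. After $I$ iterations, we have
\[
 G\le(3/4)^I2^J\Gamma^2+\eta/2\le\eta.
\]

Let $\delta_k:=\cE(g)-\OPT_k$ after $k$ outer iterations. Then $\delta_0=0$, and Lemma~\ref{lem:doubling} gives $\delta_{k+1}\le3\delta_k+\eta$. Thus $\delta_J\le3^J\eta=1/\Gamma$. By Eq.~\eqref{eq:range}, any $w\ge\one$ with $\cE(w)\le\cE(\one)$ has $\|w\|_\infty\le\Gamma^3\le2^J$. Hence $\OPT_J=\OPT_\infty$, and Lemma~\ref{lem:minimizer} completes the proof.
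\end{proof}

\begin{thebibliography}{KLOS14}

\bibitem[AHK12]{ahk12}
S.~Arora, E.~Hazan, and S.~Kale.
The multiplicative weights update method: a meta-algorithm and applications.
\emph{Theory of Computing}, 2012.

\bibitem[BLL$^+$21]{bll21}
J.~van den Brand, Y.~T. Lee, Y.~P. Liu, T.~Saranurak, A.~Sidford, Z.~Song, and D.~Wang.
Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances.
In \emph{STOC}, 2021.

\bibitem[CKL$^+$22]{ckl22}
L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva.
Maximum flow and minimum-cost flow in almost-linear time.
In \emph{FOCS}, 2022.

\bibitem[CLS19]{cls19}
M.~B. Cohen, Y.~T. Lee, and Z.~Song.
Solving linear programs in the current matrix multiplication time.
In \emph{STOC}, 2019.

\bibitem[DKN$^+$24]{dkn24}
D.~Dadush, Z.~K. Koh, B.~Natura, N.~Olver, and L.~A. V\'egh.
A strongly polynomial algorithm for linear programs with at most two nonzero entries per row or column.
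In \emph{STOC}, 2024.

\bibitem[DS08]{ds08}
S.~I. Daitch and D.~A. Spielman.
Faster approximate lossy generalized flow via interior point algorithms.
In \emph{STOC}, 2008.

\bibitem[GPT91]{gpt91}
A.~V. Goldberg, S.~A. Plotkin, and \'E.~Tardos.
Combinatorial algorithms for the generalized circulation problem.
\emph{Mathematics of Operations Research}, 1991.

\bibitem[Hoc04]{hoc04}
D.~S. Hochbaum.
Monotonizing linear programs with up to two nonzeroes per column.
\emph{Operations Research Letters}, 2004.

\bibitem[HS90]{hs90}
D.~S. Hochbaum and J.~G. Shanthikumar.
Convex separable optimization is not much harder than linear optimization.
\emph{Journal of the ACM}, 1990.

\bibitem[JKLS25]{jkls25}
S.~Jiang, M.~Kapralov, L.~Li, and A.~Sidford.
Generalized flow in nearly-linear time on moderately dense graphs.
In \emph{FOCS}, 2025.

\bibitem[Kar84]{kar84}
N.~Karmarkar.
A new polynomial-time algorithm for linear programming.
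\emph{Combinatorica}, 1984.

\bibitem[Kha79]{kha79}
L.~G. Khachiyan.
A polynomial algorithm in linear programming.
\emph{Doklady Akademii Nauk SSSR}, 1979.

\bibitem[KJ01]{kj01}
E.~Kofman and S.~Junco.
Quantized-state systems: a DEVS approach for continuous system simulation.
\emph{Transactions of the Society for Modeling and Simulation International}, 2001.

\bibitem[KLOS14]{klos14}
J.~A. Kelner, Y.~T. Lee, L.~Orecchia, and A.~Sidford.
An almost-linear-time algorithm for approximate max flow in undirected graphs, and its multicommodity generalizations.
In \emph{SODA}, 2014.

\bibitem[KMY89]{kmy89}
M.~Kojima, S.~Mizuno, and A.~Yoshise.
A primal-dual interior point algorithm for linear programming.
In \emph{Progress in Mathematical Programming}, Springer, 1989.

\bibitem[Kor76]{kor76}
G.~M. Korpelevich.
The extragradient method for finding saddle points and other problems.
\emph{Ekonomika i Matematicheskie Metody}, 1976.

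\bibitem[LRW25]{lrw25}
J.~Li, S.~Rao, and D.~Wang.
Congestion-approximators from the bottom up.
In \emph{SODA}, 2025.

\bibitem[LS14]{ls14}
Y.~T. Lee and A.~Sidford.
Path finding methods for linear programming: solving linear programs in $\widetilde O(\sqrt{\mathrm{rank}})$ iterations and faster algorithms for maximum flow.
In \emph{FOCS}, 2014.

\bibitem[Nem04]{nem04}
A.~Nemirovski.
Prox-method with rate of convergence $O(1/t)$ for variational inequalities with Lipschitz continuous monotone operators and smooth convex-concave saddle point problems.
\emph{SIAM Journal on Optimization}, 2004.

\bibitem[Pen16]{pen16}
R.~Peng.
Approximate undirected maximum flows in $O(m\,\mathrm{polylog}(n))$ time.
In \emph{SODA}, 2016.

\bibitem[Ren88]{ren88}
J.~Renegar.
A polynomial-time algorithm, based on Newton's method, for linear programming.
\emph{Mathematical Programming}, 1988.

\bibitem[RST14]{rst14}
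H.~R\"acke, C.~Shah, and H.~T\"aubig.
Computing cut-based hierarchical decompositions in almost linear time.
In \emph{SODA}, 2014.

\bibitem[She13]{she13}
J.~Sherman.
Nearly maximum flows in nearly linear time.
In \emph{FOCS}, 2013.

\bibitem[Son26]{son26}
Z.~Song.
Solving linear programs in the matrix multiplication time.
arXiv preprint, November 2026.

\bibitem[Top78]{top78}
D.~M. Topkis.
Minimizing a submodular function on a lattice.
\emph{Operations Research}, 1978.

\bibitem[TSF26]{tsf26}
Two-sparse finite-sum optimization.
arXiv:2612.06765, 2026.

\bibitem[Vai89]{vai89}
P.~M. Vaidya.
Speeding-up linear programming using fast matrix multiplication.
In \emph{FOCS}, 1989.

\bibitem[Way02]{way02}
K.~D. Wayne.
A polynomial combinatorial algorithm for generalized minimum cost flow.
\emph{Mathematics of Operations Research}, 2002.

\end{thebibliography}

\end{document}
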